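# Cycles with as many chords as vertices: a superlinear lower bound and an $O(n\log^* n)$ upper bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Erdős and Staton asked whether sufficiently large constant average degree forces a cycle with at least as many chords as vertices. We show that it does not: there are graphs of arbitrarily large average degree in which every cycle $C$ has at most $\varepsilon|C|$ chords. In the other direction, average degree $O(\log^* n)$ forces such a cycle, and in regular graphs constant degree does. The general upper bound uses a weighted version of Wang's $\omega$-maximal graphs.

## 1. Introduction

Let $f(n)$ be the largest number of edges in an $n$-vertex graph in which every cycle has fewer chords than vertices. The problem of estimating $f(n)$, and in particular of deciding whether $f(n)=O(n)$, was raised by Chen, Erdős and Staton [4] in 1996. It is Erdős Problem 642 in [3].

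**Previous results.** Chen, Erdős and Staton noted that $f(n)=O(n^{3/2})$. Draganić, Methuku, Munhá Correia and Sudakov [7] proved $f(n)=O(n\log^8 n)$.

Draganić and Girão [6] proved that large constant minimum degree forces a cycle $C$ with $|C|/\log^{O(1)}|C|$ chords. They expected that it forces linearly many chords, and proposed regular graphs as a first case. They also conjectured that average degree $O(\log\log n)$ forces a cycle with $|C|/2$ chords [6, Conjecture 5.1].

An upper bound of essentially $n\log\log n$ for $f(n)$ is announced in [5], where the original question is listed as open. No superlinear lower bound appears to have been known.

**New results.** We answer the question in the negative. Below, $\alpha$ is the inverse Ackermann function and $\log^*$ is the iterated logarithm.

**Theorem 1.** For every integer $k\ge3$ there is a bipartite graph of average degree at least $k$ in which every cycle $C$ has at most $2|C|/k$ chords. Moreover, $f(n)=\Omega\big(n\,\alpha(n)/\log\alpha(n)\big)$.

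**Theorem 2.** For every $t\geq 1$ there is $c_t$ such that every graph on $n\ge2$ vertices with average degree at least $c_t\log^* n$ has a cycle $C$ with at least $t|C|$ chords. In particular, $f(n)=O(n\log^* n)$.

**Theorem 3.** There is $c>0$ such that, for all sufficiently large $d$, every $d$-regular graph has a cycle $C$ with at least $cd|C|$ chords.

Theorem 2 proves the conjecture of Draganić and Girão and improves on the announced bound. Theorem 3 settles the regular case and is optimal up to the value of $c$. The exact growth of $f(n)/n$ between our two bounds remains open.

**Methods.** Wang [14], generalising Tomon [13], passes to a subgraph maximising $d(H)/\omega(|H|)$ for a slowly growing function $\omega$. Maximality gives expansion that survives deletions, so paths can be joined greedily. In Section 4 we apply this idea to hypergraphs. We take $\omega$ bounded, in the spirit of [9], and add a logarithmic penalty for large degrees. The resulting expansion depends only on the logarithm of the maximum degree, and not on the number of vertices.

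This produces a dense subgraph covered by few paths. Section 3 turns such a subgraph into one cycle with many chords. The construction for Theorem 1 is independent of these arguments. It selects a subgraph of a layered random graph of the type used by Pyber, Rödl and Szemerédi [12].

We use two published theorems.

* **(Alon [1].)** For every $\varepsilon>0$ and all large $d$, the edges of any $d$-regular graph can be partitioned into at most $(1+\varepsilon)d/2$ linear forests.
* **(Pyber–Rödl–Szemerédi [12]; strengthened in [8].)** For every $r$ there is $b_r$ such that every graph with maximum degree $\Delta\ge2$ and average degree at least $b_r\log\Delta$ has an $r$-regular subgraph.

Logarithms are to base 2, and $|H|$ is the number of vertices of $H$. A single vertex counts as a path. For $K\ge1$, a graph is **$K$-poor** if the vertex set of every cycle $C$ spans at most $K|C|$ edges. This property passes to subgraphs.

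## 2. Proof of Theorem 1

Fix $k\ge3$ and put
$$m=\lceil\log(4k^3)\rceil,\qquad g=2^m,\qquad D_1=k,\qquad D_{t+1}=D_t^{20k},\qquad q(t)=D_{t+1}^{\,g}.$$
Writing $F^{(j)}$ for the $j$-fold iterate of $F$, define
$$F_0(t)=t+1,\qquad F_{y+1}(t)=F_y^{(q(t))}(t+1).$$
Finally, let $T=F_{km}(0)$, $n=D_{T+1}$ and $s_t=n/D_t^{10k}$.

### 2.1 The host graph

Let $A$ be a set of $n$ vertices. For each $t\le T$, independently, partition $A$ uniformly at random into $n/D_t$ labelled classes of size $D_t$. For each class add a new vertex, called a *hub*, adjacent to the members of that class. These hubs and edges form *layer $t$*. There are at most $2n$ vertices in total.

**Lemma 2.1.** With positive probability, for every $t\le T$, every set of $s\le s_t$ vertices spans at most $(1+1/k)s$ edges from layers $1,\dots,t$.

*Proof.* Let $2\le s\le s_t$, $D=D_t$ and $\mu=\lfloor(1+1/k)s\rfloor+1\le n/2$. Any $\mu$ specified edges of these layers are all present with probability at most $(2D/n)^\mu$. Since $\mathrm esD/n\le1$, the failure probability for $(s,t)$ is at most
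$$\Big(\frac{2\mathrm en}{s}\Big)^s\Big(\frac{\mathrm es}{2}\Big)^\mu\Big(\frac{2D}{n}\Big)^\mu
\le\Big(2\mathrm e^2D\Big(\frac{\mathrm esD}{n}\Big)^{1/k}\Big)^s
\le(2\mathrm e^3D^{-8})^s\le D^{-2s}.$$
The sum over $s$ and $t$ is less than 1. ∎

Fix a host graph with this property.

### 2.2 Selecting the subgraph

Start with all the vertices and no edges. Edges are added in rounds. Performing round $t$ *on* a set $U\subseteq A$ means adding the layer-$t$ edge at each vertex of $U$. A set is *$s$-separated* if its vertices have pairwise distance at least $s$ in the current graph.

For $1\le i\le k$ and $1\le j\le m$, define the following procedure. It is called only when $U$ is $2^j$-separated and all its vertices have degree $i-1$.

> **Build$(U,i,j)$.**
>
> * If $j<m$, partition $U$ into as few $2^{j+1}$-separated sets as possible. Call Build$(U',i,j+1)$ for each part $U'$ in turn.
> * If $j=m$, perform the next round on $U$. Then, if $i<k$, call Build$(U,i+1,1)$.

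Let $G$ be the graph produced by Build$(A,1,m)$. Every edge added during a call on $U$ joins $U$ to a hub that was isolated when the call began.

*The separation requirement is maintained.* Every subset of $A$ is 2-separated, so only the case $j<m$ needs checking. Consider the moment when a part $U'$ is reached, and a path between two vertices of $U'$.

If the path uses no edge added since $U$ was partitioned, its length is at least $2^{j+1}$. Otherwise, its portion before the first new edge is an old path from $U'$ to an earlier part of $U$, so it has length at least $2^j$. The same holds for its portion after the last new edge. Hence $U'$ is still $2^{j+1}$-separated.

*There are enough layers.* After $t$ rounds the maximum degree is at most $D_{t+1}$. By greedy colouring, a partition made at that time has at most $q(t)$ parts. Give Build$(\cdot,i,j)$ the height $y=(k-i)m+m-j$. By induction on $y$, a call of height $y$ that begins after $t$ rounds ends after at most $F_y(t)$ rounds. So at most $T$ rounds occur.

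Every vertex of $A$ has degree $k$ in $G$. Thus $G$ has average degree at least $k$.

### 2.3 Counting chords

Let $C$ be a cycle of $G$. If $|C|\le s_T$, then $C$ has at most $|C|/k$ chords by Lemma 2.1. Otherwise let $\theta$ be least with $|C|>s_\theta$. By Lemma 2.1, $V(C)$ spans at most $(1+1/k)|C|$ edges from layers before $\theta$.

Call $a\in A$ *pending* if it receives an edge in some round $t\ge\theta$. We show that
$$C\text{ contains at most }|C|/k^2\text{ pending vertices.}\tag{1}$$
It follows that $V(C)$ spans at most $(1+2/k)|C|$ edges, as required.

We may assume that round $\theta$ takes place. At that moment, let the calls in progress with third argument $m$ be Build$(U_i,i,m)$ for $1\le i\le j$. Then $A=U_1\supseteq\dots\supseteq U_j$. These calls performed rounds $t_1<\dots<t_j=\theta$ on $U_1,\dots,U_j$ respectively. Let $W_i$ be the set of pending vertices $a$ on $C$ for which $i$ is the largest index with $a\in U_i$.

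Each $a\in W_i$ has exactly one edge from the rounds in $[t_i,\theta]$. This is clear for $i=j$. For $i<j$, all edges that $a$ receives after round $t_i$ are added during one call Build$(U',i+1,m)$, different from the call on $U_{i+1}$. That call runs entirely before or entirely after round $\theta$. Since $a$ is pending, it runs after.

Fix $i$. Call a hub *middle* if its layer lies in $[t_i,\theta]$, and *late* if its layer exceeds $\theta$. The number $h$ of late hubs satisfies
$$h\le 2n/D_{\theta+1}=2s_\theta/D_\theta^{10k}\le2|C|/k^{30}.$$

Suppose $C$ has at least two vertices in $U_i$. They cut $C$ into segments. All neighbours of a middle hub lie in $U_i$, so a segment containing a middle hub consists of two edges at that hub. Each $a\in W_i$ has only one middle neighbour, so it is an end of a segment with no middle hub.

Such a segment either contains a late hub, or was present before round $t_i$. In the second case it has length at least $g$, because $U_i$ was $g$-separated at that time. So there are at most $h+|C|/g$ such segments.

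Allowing for the case $|V(C)\cap U_i|\le1$, and using $|C|>s_T\ge k^{30}$, we get
$$|W_i|\le 2|C|/g+2h+1\le |C|/k^3 .$$
Summing over $i$ proves (1).

### 2.4 The order of the graph

Put $\Phi_0(x)=x+1$, $\Phi_{y+1}(x)=\Phi_y^{(x)}(x)$ and $\alpha(N)=\min\{y:\Phi_y(y)\ge N\}$. Let $k$ be large. For $t\ge k$ we have $t+1\le q(t)\le\Phi_3(t)$. By induction, $F_y(t)\le\Phi_{2y+3}(t)$ for $t\ge k$, since
$$F_{y+1}(t)\le\Phi_{2y+4}(q(t))\le\Phi_{2y+4}^{(2)}(t)\le\Phi_{2y+5}(t).$$
Hence $|G|\le q(T)\le\Phi_y(y)$ for $y=2km+4=O(k\log k)$.

Given large $N$, we can therefore choose $k=\Omega(\alpha(N)/\log\alpha(N))$ with $|G|\le N$. Taking $\lfloor N/|G|\rfloor$ disjoint copies of $G$ and adding isolated vertices gives $f(N)\ge kN/4$. This proves Theorem 1. ∎

## 3. From few paths to one cycle

**Proposition 3.1.** There is an absolute integer constant $c_0$ with the following property. Let $H$ be $K$-poor with maximum degree at most $\Delta$. If $V(H)$ can be partitioned into at most $\max\{4,\,e(H)/(c_0\Delta)\}$ paths, then $e(H)\le c_0K|H|$.

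*Proof of Theorem 3 from Proposition 3.1.* For large $d$, Alon's theorem partitions the vertex set of a $d$-regular graph $H$ into at most $|H|/(2c_0)=e(H)/(c_0d)$ paths. So $H$ is not $K$-poor for $K=d/(3c_0)$. ∎

We first treat a bounded number of paths. The covering by five boxes below is a planar case of an idea in [2].

**Lemma 3.2.** If $H$ is $K$-poor and $V(H)$ is partitioned into $p$ paths, then $e(H)\le12Kp|H|$.

*Proof.* Let $P,Q$ be disjoint paths. View the edges between them as points of the grid $P\times Q$. Two distinct points determine a cycle, and its vertex set spans every edge in the axis-parallel box with those points as opposite corners. So the box spanned by any two points, distinct or not, contains at most $K(|P|+|Q|)$ points.

Let $l,r,t,b$ be leftmost, rightmost, top and bottom points. The five boxes spanned by $lr,lt,rt,lb,rb$ cover all the points. Hence
$$e(P,Q)\le5K(|P|+|Q|).\tag{2}$$

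Next split a single path $P$ into consecutive intervals. Let $I_1$ be its first vertex. Let $I_{j+1}$ end at the last vertex of $P$ with a neighbour in $I_1\cup\dots\cup I_j$. Every edge of $H[V(P)]$ lies within an interval or joins consecutive intervals.

The last vertex of $I_{j+1}$ has a neighbour in $I_j$. So $I_{j+1}$ is a single vertex or lies on a cycle within $I_j\cup I_{j+1}$. In either case it spans at most $K(|I_j|+|I_{j+1}|)$ edges. Together with (2), this gives $e(H[V(P)])\le12K|P|$. Summing over all paths and pairs of paths gives $e(H)\le(12+5(p-1))K|H|$. ∎

A *covered graph* is a nonempty graph $H$ with a partition of its vertices into $p$ paths. Its parameters are $p$, $\rho=e(H)/|H|$ and $\Lambda=e(H)/p$.

**Lemma 3.3.** Let $J$ be an integer exceeding a suitable absolute constant, and let $x=4^{J^2}$. Let $H$ be a $K$-poor covered graph with maximum degree at most $\Delta$, with $\rho\ge2K$ and $\Lambda\ge\Delta x^{17}$. Then some subgraph of $H$ can be covered so that its parameters satisfy $\rho'\ge(1-12/J)\rho$ and either

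* **(a)** $\Lambda'\ge x\Lambda$, or
* **(b)** $p'\le4^J$ and $\Lambda'\ge\Lambda/x^2$.

*Proof.* Write $e=e(H)$. The *volume* of a vertex set is the sum of its degrees in $H$. For $a\ge2\Delta$, any $z$ disjoint paths and cycles can be split greedily into at most $z+4e/a$ subpaths of volume at most $a$. We call these subpaths *arcs*.

The *surplus* of a set $W$ is
$$\sigma(W)=e(H[W])-(1-12/J)\rho|W|.$$
Thus $\sigma(V(H))=12e/J$. Deleting vertices reduces the surplus by at most their volume. We will extract disjoint sets while losing at most $10e/J$ of the total surplus.

Put $r=2^J$, $a_i=\Lambda/r^{2i}$ and $N_i=5e/a_i$ for $0\le i\le J$. Then $N_{i-1}=N_i/r^2$ and $N_J=5px$.

**Step 1: removing regions of slow growth.** At the start of round $i\ge1$ we have a set $W$, spanned by a linear forest $F$ with at most $N_{i-1}$ components. Initially $W=V(H)$. Split $F$ into at most $N_i$ arcs of volume at most $a_i$.

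Build a matching $M$ in $H[W]$ by considering the arcs in turn. Each arc adds edges from itself to distinct other arcs, each edge disjoint from those already in $M$. It stops after $r^2$ edges, or when it cannot continue. Call an edge of $H$ *blocked* if it meets $V(M)$. There are at most $2r^2N_i\Delta\le e/J^2$ blocked edges.

Let $\Gamma$ be the multigraph obtained from $F\cup M$ by contracting the arcs. If an arc has fewer than $r^2$ neighbours in $\Gamma$, it stopped early. In that case every unblocked edge of $H[W]$ leaving it goes to one of its $\Gamma$-neighbours.

Call an arc *thin* if its ball of radius $r$ in $\Gamma$ contains at most $r^2$ arcs. If the thin arcs have total volume at most $2e/J$, go to Step 2.

Otherwise, repeat the following while a thin arc remains. Let $B_j$ be its ball of radius $j$ in the remaining part of $\Gamma$. Since $(1+J^{-2})^r>r^2$, some $j<r$ satisfies $|B_{j+1}\setminus B_j|\le|B_j|/J^2$. Set aside the union of the arcs in $B_j$ as a *piece*, and delete the arcs in $B_{j+1}\setminus B_j$. Each arc of $B_j$ has fewer than $r^2$ neighbours in $\Gamma$, so all edges from the piece to the remainder are blocked.

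The surplus lost in the round is at most $N_ia_i/J^2+e/J^2=6e/J^2$. The remaining arcs are the paths for the next round.

Each such round removes volume greater than $2e/J$, so we reach Step 2 in some round $i\le J$. Step 1 loses at most $6e/J$. Every piece is covered by at most $4^J$ paths, and the pieces use at most $2N_J=10px$ paths in total.

**Step 2: turning the remaining paths into cycles.** Let $E_F$ be the set of edges of $\Gamma$ that come from $F$. Let $Z$ be a smallest edge set of $\Gamma$ with the same odd-degree vertices as $E_F$. Then $Z$ is an edge-disjoint union of at most $N_{i-1}$ paths.

We bound the number of non-thin arcs met by $Z$. Along each of its paths, mark the first non-thin arc, then the first non-thin arc at least $2r+1$ steps later, and so on. Marks on different paths count as different. Two marks are *close* if their arcs are at distance at most $2r$ in $\Gamma$.

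Take a maximal family of disjoint close pairs, and view it as a multigraph on the paths of $Z$. Suppose it has a cycle of length $h\ge1$. We obtain a closed walk in $\Gamma$ made of $h$ edge-disjoint subpaths of $Z$, each of length at least $2r+1$, and $h$ walks of length at most $2r$. Adding this walk to $Z$ modulo 2 contradicts minimality.

So there are at most $N_{i-1}$ pairs. The unpaired marks have disjoint balls of radius $r$, each with more than $r^2$ arcs. Hence there are at most $3N_i/r^2$ marks, and $Z$ meets at most $9N_i/r$ non-thin arcs.

The set $E_F\triangle Z$ has even degree at every arc. Regard it as a set of edges of $F\cup M$. Inside each arc, add the unique set of path edges that makes all degrees even. Since $F\cup M$ has maximum degree at most 3, the result is a family of vertex-disjoint cycles. Each cycle uses an edge of $E_F\triangle Z$, so there are at most $2N_i\le10px$ cycles.

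These cycles cover every arc that avoids $Z$ and is not a whole component of $F$. Delete the uncovered vertices of $W$. Their volume is at most $2e/J+10N_ia_i/r\le3e/J$.

**Step 3: merging the cycles.** We maintain a family of disjoint paths and cycles, starting with the cycles from Step 2. It always has at most $10px$ members. Put $\lambda=\Lambda/x^2$.

While there are more than $4p/x^2$ cycles, split the family afresh into at most $5px^2$ arcs of volume at most $\lambda$. Then apply the first available operation below.

*Operation 1.* If a cycle sends at most $\lambda$ edges to the other members, delete it. Since $H$ is $K$-poor and $(1-12/J)\rho\ge K$, this loses at most $\lambda$ of the surplus.

*Operation 2.* Suppose two disjoint edges join an arc of a cycle to an arc of another member. Add both edges, and in each arc remove the stretch strictly between their ends. This splices the cycle into the other member and loses at most $2\lambda$.

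*Operation 3.* Otherwise, we destroy at least $x^3$ cycles, create no cycle, increase the number of paths by one, and lose at most $2x^3\lambda$. We now show how.

Call a cycle *small* if its volume is at most $\Lambda x^2$. There are more than $2p/x^2$ small cycles, each with at most $3x^4$ arcs. As Operation 1 is unavailable, at least $e/x^4$ edges join a small cycle to another member. Among them choose a matching $M_0$ of size at least $e/(2\Delta x^4)\ge px^{13}/2$. As Operation 2 is unavailable, $M_0$ has at most one edge between any two arcs.

Put $h=7x^7$. Obtain $M_{j+1}$ from $M_j$ by deleting every edge with an end among the first $h$ or last $h$ vertices of $V(M_j)$ on some arc. In $2x^3$ steps at most $140px^{12}$ edges are deleted, so $M_{2x^3}$ is nonempty.

Choose $vu\in M_{2x^3}$ with $v$ on a small cycle. Open that cycle into a path ending at $v$, and regard the arc of $v$ as visited. We now move this end by a version of Pósa's rotation [11].

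Suppose that $v$ is the moving end, $vu\in M_j$ with $j\ge1$, and $u$ lies in an unvisited arc $\beta$. Then $u$ is an interior vertex of $\beta$. Add $vu$, and delete an edge of $\beta$ at $u$, chosen so that no new cycle is formed. The number of paths is unchanged. If $\beta$ lay on a cycle, that cycle is absorbed into the path. The arc $\beta$ is now visited.

On the side of the deleted edge, $\beta$ has at least $h$ ends of edges of $M_{j-1}$, and these edges lead to distinct arcs. Forbid all visited arcs, and all arcs of small cycles that contained a visited arc. As long as at most $2x^3$ arcs have been visited, at most $6x^7<h$ arcs are forbidden. So some such edge $v'u'$, with $v'\in\beta$, leads to an allowed arc. Delete the vertices of $\beta$ strictly between $u$ and $v'$, making $v'$ the moving end.

Stop after visiting $2x^3$ arcs. Of any two consecutive visited arcs, at least one lay on a small cycle, and no small cycle is visited twice. So at least $x^3$ cycles have been destroyed. Only vertices of visited arcs were deleted. This completes Operation 3.

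Step 3 loses at most $2\lambda\cdot10px=20e/x\le e/J$. At its end there are at most $10p/x^2$ paths and $4p/x^2$ cycles. So the remaining set $W^*$ is covered by at most $14p/x^2$ paths.

**Conclusion.** The pieces and $W^*$ have total surplus at least $2e/J$. Charge each piece $\Lambda/x^2$ per covering path, and charge $W^*$ the amount $x\Lambda$ per covering path. The total charge is at most $24e/x<2e/J$. So one of these sets has surplus greater than its charge. It has the required density, and it satisfies (b) if it is a piece and (a) if it is $W^*$. ∎

*Proof of Proposition 3.1.* Fix a large absolute integer $J_0$, and take $c_0$ large in terms of $J_0$. Lemma 3.2 handles $p\le4$. So assume that $\Lambda\ge c_0\Delta$ and $\rho\ge4K$. Write $x_J=4^{J^2}$.

First apply Lemma 3.3 repeatedly, with $J=\lfloor\sqrt{\log(\Lambda/\Delta)/34}\rfloor\ge J_0$, until (b) occurs. Each occurrence of (a) multiplies $\log(\Lambda/\Delta)$ by at least $21/20$. As $\Lambda\le e(H)$ throughout, (b) eventually occurs. We then have
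$$p\le4^J\qquad\text{and}\qquad\Lambda\ge\Delta x_J^{15}.\tag{3}$$

While $J\ge2J_0$, apply the lemma with $J'=\lfloor J/2\rfloor$. This is allowed since $x_{J'}^{17}\le x_J^{15}$. Outcome (a) is impossible, because $\Lambda'\le p\Lambda<x_{J'}\Lambda$. So (3) holds with $J'$ in place of $J$, and we continue with $J'$.

In each phase the sum of the values $1/J$ is bounded by a geometric series with sum $O(1/J_0)$. So the density always stays at least half its initial value $\rho$. In particular it stays at least $2K$, which justifies every application. We finish with at most $16^{J_0}$ paths, and Lemma 3.2 gives $\rho/2\le12K\cdot16^{J_0}$. ∎

## 4. Using $\omega$-maximal hypergraphs

Hypergraphs may have repeated edges. The *incidence graph* of a hypergraph joins each hyperedge to its vertices.

**Proposition 4.1.** For every integer $K\ge1$ there are integers $k,M$ such that the following holds for all sufficiently large integers $\ell$. Let $\mathcal H$ be a nonempty $k$-uniform hypergraph with maximum degree at most $\Delta=2^\ell$ and with $e(\mathcal H)\ge4\ell^M|\mathcal H|$. Then its incidence graph is not $K$-poor.

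We take
$$s=2K+1,\qquad k'=7c_0K,\qquad k=k'+2s,\qquad M=15ks.$$
In this section, implicit constants depend only on $K$.

### 4.1 The maximal subhypergraph

Let $\omega(y)=2-1/\log(2y)$. For $y\ge1$ this is increasing, with values in $[1,2)$. Give each hyperedge $a$ the weight
$$w_{\mathcal H}(a)=2-\frac1{k\ell}\sum_{b\in a}\log\deg_{\mathcal H}(b)\ \in[1,2],$$
and let $w(\mathcal H)$ be the total weight. Weights are recomputed in subhypergraphs, where they can only increase.

Replace $\mathcal H$ by a nonempty subhypergraph maximising
$$\frac{w(\mathcal H)}{|\mathcal H|\,\omega(|\mathcal H|)}.$$
It has $n$ vertices and $N\ge\ell^Mn$ hyperedges, and no isolated vertices.

**Lemma 4.2.** Let $X,Y_1,Y_2,\dots$ be disjoint vertex sets with $|X|\le n/4$ and $1\le|Y_i|\le\min\{n/4,\Delta^3\}$. Suppose that every hyperedge meeting $Y_i$ lies in $Y_i\cup X$. Then $Y=\bigcup Y_i$ satisfies $|Y|\le1100k\ell^3|X|$.

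*Proof.* Put $\rho=w(\mathcal H)/n$. By maximality, a subhypergraph on $y$ vertices has weight at most $\rho y\,\omega(y)/\omega(n)\le\rho y$.

Let $A_i$ be the set of hyperedges meeting $Y_i$. These sets are disjoint. Applying the bound to $\mathcal H-Y$ shows that $\bigcup A_i$ has weight at least $\rho|Y|$ in $\mathcal H$.

Let $X_i$ consist of the vertices of $X$ with more than half of their hyperedges in $A_i$. The sets $X_i$ are disjoint. Call $a\in A_i$ *shared* if $a\not\subseteq Y_i\cup X_i$, and let $z$ be the total number of shared hyperedges.

Form a random subhypergraph by keeping $X$, and keeping each $Y_i$ together with $A_i$ independently with probability $1/2$. Let $a\in A_i$ be shared and let $b\in a\setminus(Y_i\cup X_i)$. Given that $a$ is kept, the expected new degree of $b$ is at most $\frac34\deg b$. By Jensen's inequality, the weight of $a$ then rises in expectation by at least $\log(4/3)/(k\ell)\ge2/(5k\ell)$. Hence
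$$\frac{\rho|Y|}2+\frac z{5k\ell}\le\rho\Big(|X|+\frac{|Y|}2\Big),$$
so $z\le5k\ell\rho|X|$.

Each set $Y_i\cup X_i$ has size $y\le\min\{n/2,\Delta^5\}$. For such $y$,
$$\omega(n)-\omega(y)\ge\frac1{\log(2y)\log(4y)}\ge\frac1{49\ell^2}.$$
So $\omega(y)/\omega(n)\le1-\gamma$, where $\gamma=1/(100\ell^2)$. Applying maximality to each $Y_i\cup X_i$ and summing gives
$$\rho|Y|-2z\le(1-\gamma)\rho(|Y|+|X|).$$
Therefore $\gamma|Y|\le(1+10k\ell)|X|$. ∎

For the rest of the section, suppose that the incidence graph $G$ of $\mathcal H$ is $K$-poor. Then $G$ contains no $K_{s,s}$. We will find a subgraph that contradicts Proposition 3.1. Put
$$\varepsilon=\ell^{-5},\qquad L=\ell^7,\qquad q=\ell^{-14},\qquad\pi=q^{k'},\qquad R=\ell^{13}/\pi .$$

### 4.2 A small set to receive the chords

We first control codegrees, in the spirit of [8]. Call $b'$ a *friend* of $b$ if at least $\deg(b)/R$ hyperedges contain both. A vertex is its own friend, and it has at most $kR$ friends.

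Discard each hyperedge that contains $s$ friends of one of its vertices. Since $G$ is $K_{s,s}$-free, at most $ns(kR)^s\le N/2$ hyperedges are discarded. Degrees still refer to $\mathcal H$. In each remaining hyperedge $a$, choose:

* a vertex $x(a)$ of least degree;
* a vertex $y(a)$ of least degree among those that are not friends of $x(a)$;
* a set $h(a)$ of $k'$ vertices that are friends of neither $x(a)$ nor $y(a)$.

Call $x(a)$ and $y(a)$ the *ends* of $a$. We have $\deg x(a)\le\deg y(a)\le\deg c$ for all $c\in h(a)$. By pigeonhole, there are $g\le\Delta$ and a set $A_1$ of at least $N/(4\ell)$ remaining hyperedges with $g\le\deg y(a)<2g$.

Let $W$ contain each vertex of degree at least $g$ independently with probability $q$. Then $\mathbb E|W|\le qkN/g$. Call $a\in A_1$ *usable* if $h(a)\subseteq W$, an event of probability $\pi$.

Condition on $a$ being usable, and let $v$ be an end of $a$. At most $k\deg(v)/R$ hyperedges through $v$ meet $h(a)$. So the expected number of usable hyperedges through $v$ is at most $(\pi+k/R)\deg v\le4\pi g$.

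Let $A_2$ consist of the usable hyperedges whose two ends each lie in at most $16\pi g$ usable hyperedges, and put $U=|A_2|$. Markov's inequality gives $\mathbb EU\ge\pi N/(8\ell)$. Fix an outcome with
$$U\ge\frac{\pi N}{16\ell}+\frac{\pi g}{16k\ell q}|W|.$$
Put $\tau=U/(\pi g)$. Every vertex is an end of at most $16\pi g$ members of $A_2$. Hence
$$\frac N{16\ell g}\le\tau\le16n,\qquad1\le|W|\le16k\ell q\tau.\tag{4}$$
In particular, $\varepsilon\tau\ge L$ and $\varepsilon\tau\ge n/\Delta$.

### 4.3 The initial paths

View $A_2$ as a multigraph in which $a$ joins its two ends. A *caterpillar* is a path with $L$ edges, called its spine, with $\ell^4$ leaves attached to each spine vertex. We choose vertex-disjoint caterpillars greedily until the number $S$ of spine edges is at least $\varepsilon\tau$.

For $c\in W$, let $u(c)$ count the $a\in A_2$ with $c\in h(a)$. The *load* of $c$ is the number of chosen spine edges $a$ with $c\in h(a)$. Call $c$ *full* if its load is at least $\beta u(c)$, where $\beta=4k\varepsilon/(\pi g)$. A new caterpillar may not use an edge $a$ for which $h(a)$ contains a full vertex.

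We check that the choice is possible while $S<\varepsilon\tau$. The earlier caterpillars have at most $4\ell^4S$ vertices, which exclude at most $64U/\ell\le U/4$ edges. Full vertices exclude at most $kS/\beta\le U/4$ edges.

From the remaining multigraph, repeatedly delete vertices with fewer than $4\ell^{11}$ distinct neighbours. By the choice of ends, every edge at a vertex $v$ has multiplicity at most $\deg(v)/R$. So at most $4\ell^{11}kN/R<U/2$ edges are deleted. What remains is nonempty, and each of its vertices has at least $4\ell^{11}$ distinct neighbours. It therefore contains a caterpillar.

At the end, $\varepsilon\tau\le S\le2\varepsilon\tau$, and each $c\in W$ has load at most $\beta u(c)+L$. By (4),
$$L|W|=O(S/\ell).\tag{5}$$

The spines give disjoint paths in the incidence graph $G$. Add each vertex of $W$ not on a spine as a one-vertex path. We now have at most $2S/L$ paths. Their vertex set spans $k'S$ *designated* edges of $G$, namely the pairs $ac$ with $a$ a spine edge and $c\in h(a)$.

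### 4.4 Joining the paths

We maintain sets $X,Y_1,Y_2,\dots$ such that every hyperedge of $\mathcal H$ meeting $Y_i$ lies in $Y_i\cup X$. Initially there are no sets $Y_i$, and $X$ consists of $W$ and all vertices of the spine hyperedges. Throughout, $X$ contains every vertex of $\mathcal H$ on a path, and all vertices of every hyperedge on a path.

Write $Y=\bigcup Y_i$. A vertex of $\mathcal H$ is *live* if it is outside $X\cup Y$. It is *attached* if it shares a hyperedge with a live vertex. The *live graph* joins two live vertices when they share a hyperedge.

Put $r=\ell^6$. While the number $p$ of paths exceeds $\max\{4,n/\Delta^3\}$, do the first applicable of the following.

1. If an end of a path is not an attached vertex of $\mathcal H$, delete it from the path.

2. Otherwise, choose one end of each path and a live vertex sharing a hyperedge with it. Consider the balls of radius $r$ around these live vertices in the live graph. If two balls meet, join the two corresponding ends by a path in $G$. We can choose it to use at most $2r+2$ hyperedges, each containing a live vertex, and otherwise only live internal vertices. Its interior therefore avoids the existing paths, and its hyperedges avoid $Y$. Add all vertices of these hyperedges to $X$.

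3. If the balls are disjoint, one has at most $n/p\le\min\{n/4,\Delta^3\}$ vertices. Since $(1+\ell^{-4})^r>\Delta^3$, some smaller ball with the same centre has a next layer of at most $\ell^{-4}$ times its size. Make this ball a new $Y_i$, and add the next layer to $X$.

Rules 2 and 3 shrink the live set and rule 1 shrinks the paths, so the process ends. Rule 2 is used at most $2S/L$ times, and so adds $O(S/\ell)$ vertices to the paths. Consequently
$$|X|\le2kS+\ell^{-4}|Y|\le n/4,$$
where we used $S\le32\varepsilon n$. Lemma 4.2 now gives $|Y|\le1100k\ell^3(2kS+\ell^{-4}|Y|)$. Therefore
$$|X\cup Y|=O(\ell^3S).\tag{6}$$

It remains to count the designated edges lost under rule 1. If a spine vertex is deleted, all its $\ell^4$ leaves lie in $X\cup Y$. By (6), only $O(S/\ell)$ spine vertices are deleted. A spine hyperedge is deleted only after one of its ends, so only $O(S/\ell)$ of these are deleted.

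If $c\in W$ is deleted, then $x(a)\in X\cup Y$ for every $a\in A_2$ with $c\in h(a)$. So the sum of $u(c)$ over the deleted $c$ is at most $16k\pi g|X\cup Y|$. By (5) and (6), their total load is at most
$$64k^2\varepsilon|X\cup Y|+L|W|=O(S/\ell).$$

Let $H$ be the subgraph of $G$ induced on the final paths. We have shown that $e(H)\ge k'S/2$ and $|H|\le3S$, so $e(H)>c_0K|H|$. The maximum degree of $H$ is at most $\Delta$. Since $S\ge n/\Delta$, the number of paths is at most
$$\max\{4,S/\Delta^2\}\le\max\{4,e(H)/(c_0\Delta)\}.$$
This contradicts Proposition 3.1 and proves Proposition 4.1. ∎

## 5. Proof of Theorem 2

Let $K=\lceil t\rceil+1$, and take $k,M$ from Proposition 4.1. Put $m=b\log^* n$, where the integer $b$ is large in terms of $K$. Suppose that a $K$-poor graph on $n$ vertices has average degree at least $4m$.

Pass to a bipartite subgraph of minimum degree at least $m$, with parts $A,B$ and $|A|\ge|B|$. Keep exactly $m$ edges at each vertex of $A$. Call a vertex of $B$ *low* if its degree is now at most $m^{M+3}$.

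Suppose that at least half the vertices of $A$ have at least $m/2$ low neighbours. Then $A$ and the low vertices span a graph with average degree at least $m/4$ and maximum degree at most $m^{M+3}$. By the Pyber–Rödl–Szemerédi theorem, it has a regular subgraph of any prescribed constant degree, provided $b$ is large. By Theorem 3, this contradicts $K$-poorness.

So at least half the vertices of $A$ have at least $m/2$ neighbours that are not low. Define
$$\ell_0=m,\qquad\ell_{i+1}=\lfloor2^{\ell_i/(M+3)}\rfloor .$$
Let $B_i$ be the set of vertices of $B$ with degree in $(\ell_i^{M+3},\ell_{i+1}^{M+3}]$. As $m$ is large, $\ell_{i+2}\ge2^{\ell_i}$. Hence the sets $B_i$ with $i<I:=2\log^* n$ contain all vertices of $B$ that are not low.

Since $m\ge2kI$, there is an $i$ such that at least $|A|/(2I)\ge|A|/m$ vertices of $A$ each have at least $k$ neighbours in $B_i$. Choosing $k$ such neighbours for each of them defines a $k$-uniform hypergraph on $B_i$, whose incidence graph is $K$-poor.

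This hypergraph has maximum degree at most $2^{\ell_i}$. Also $|B_i|\le m|A|/\ell_i^{M+3}$, so its ratio of hyperedges to vertices is at least $\ell_i^{M+3}/m^2\ge4\ell_i^M$. This contradicts Proposition 4.1. Theorem 2 follows with $c_t=4b$. ∎
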